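\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\ctimes}{\mathbin{\widehat{\otimes}}}
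\newcommand{\hH}{\widehat{H}}
\newcommand{\hG}{R\widehat{\Gamma}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\pket}{\text{\rm prok\'et}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Sousperfectoid Affinoid Algebras and\\ Log Canonical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We prove that a normal $\Q$-Gorenstein affinoid $K$-algebra is sousperfectoid, i.e.\ splits off from a perfectoid algebra as a Banach module, if and only if its singularities are log canonical. There is no condition on $p$ or on the reduction. More generally, every normal affinoid $K$-algebra of log canonical type is sousperfectoid. In the $\Q$-Gorenstein case, it follows that log canonicity is exactly the condition for derived or non-derived descent of Banach modules along a homomorphism to a perfectoid algebra.
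\end{abstract}

\tableofcontents

\section{Introduction}

Tate's acyclicity holds for affinoid algebras (cf.\ \cite{Tat71}) and for perfectoid algebras (cf.\ \cite{Sch12}), but fails for general Banach algebras, even uniform ones (cf.\ \cite{Mih16} and \cite{BV18}). A basic way to go beyond these two classes is to descend from a perfectoid algebra. Following D.\ Hansen and K.\ Kedlaya (cf.\ \cite{HK} and \cite{SW20} \S 6.3), a Banach $\Q_p$-algebra $A$ is called {\it sousperfectoid} if there is a continuous homomorphism from $A$ to a perfectoid algebra which has a continuous $A$-linear retraction. Such an algebra is stably uniform, and hence satisfies Tate's acyclicity.

For algebras of continuous functions, F.\ Bambozzi and T.\ Mihara related Tate's acyclicity and effective descent for Banach modules to a geometric condition, namely that a finite family of closed subsets is a cover (cf.\ \cite{BM21}). We ask for the geometric condition behind descent from a perfectoid algebra. The first case to understand is how much of classical rigid geometry is sousperfectoid. Tate algebras are sousperfectoid, and the property passes to rational localisations and finite \'etale extensions (cf.\ \cite{SW20} Proposition 6.3.3), as well as to subalgebras which are direct summands. Thus smooth spaces, toric singularities and quotient singularities are locally sousperfectoid. We know of no earlier general criterion, and the definition does not even show that the property is local.

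Our main result, Theorem \ref{main}, is the following for a finite extension $K$ of $\Q_p$:
\begin{quote}
{\it A normal $\Q$-Gorenstein affinoid $K$-algebra is sousperfectoid if and only if it is log canonical.}
\end{quote}
Hence a boundedness condition in $p$-adic functional analysis coincides with a class of singularities from the minimal model program, whose definition involves neither $p$ nor the norm. Theorem \ref{descent} shows that both are equivalent to derived and non-derived effective descent, in the sense of \cite{BM21}, along a homomorphism to a perfectoid algebra. Without the $\Q$-Gorenstein hypothesis, we prove that log canonical type is sufficient and valuative log canonicity is necessary. We do not decide what happens between these two conditions, and we do not classify non-normal algebras.

The closest earlier results belong to commutative algebra. In characteristic $p$, the counterpart of the retraction is a Frobenius splitting. N.\ Hara and K.-i.\ Watanabe proved that $F$-pure normal $\Q$-Gorenstein singularities are log canonical (cf.\ \cite{HW02}). The converse fails at a given prime, e.g.\ for the cone over a supersingular elliptic curve, and its version for infinitely many primes is tied to the weak ordinarity conjecture of \cite{MS11}. For Noetherian rings with $p$ in the Jacobson radical, perfectoid purity was introduced in \cite{BMP24b}, and was shown to imply log canonicity in \cite{BMP24b} Theorem C and \cite{CFM26} Theorem A. Our proof of necessity adapts the cyclic cover argument of \cite{BMP24b} to Banach algebras. The main new point is sufficiency. The nearest result in that direction concerns the smaller class of log terminal singularities: the test ideal of \cite{BMP24a}, for schemes of finite type over a discrete valuation ring, becomes the multiplier ideal after inverting $p$.

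We construct the retraction from a top form with logarithmic poles. The form defines a class in $p$-adic Hodge theory, and we lift this class along the trace maps of a Kummer tower with bounded denominators. The obstruction almost vanishes when the coefficients satisfy the support condition of the perverse t-structure. This use of constructible coefficients comes from the Riemann--Hilbert functor of B.\ Bhatt and J.\ Lurie, as applied in \cite{Bha20} and \cite{BMP24a}. The coefficients attached to a log canonical singularity need not satisfy the support condition. We therefore truncate them, and use Hodge--Tate--Sen weights to show that the class comes from the truncation. This step is the reason why we work over a local field.

The paper is organised as follows. In \S \ref{Preliminaries}, we fix terminology on singularities and state the results that we use from $p$-adic Hodge theory. In \S \ref{Forms}, we show that every logarithmic top form extends to a linear map on a fixed perfectoid algebra. First, \S \ref{Weights} bounds weights. Secondly, \S \ref{Truncation} constructs the truncation. Thirdly, \S \ref{Traces} lifts classes along the tower. In \S \ref{Classification}, we prove the two directions of the main result. In \S \ref{Descent}, we deduce the statement on descent.

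\section{Preliminaries}
\label{Preliminaries}

Throughout, $K$ is a finite extension of $\Q_p$, $C$ is its completed algebraic closure, and $\mathfrak{m}_C \subset \cO_C$ is the maximal ideal. An $\cO_C$-module is {\it almost zero} if it is killed by $\mathfrak{m}_C$. We write $G_L$ for the absolute Galois group of a field $L$.

Let $A$ be an affinoid $K$-algebra. Put $A_C = A \ctimes_K C$, $\cX = \Spec A$ and $X = \Spa(A,A^{\circ})$. For a scheme $\cY$ of finite type over $A$, we denote its analytification by the corresponding roman letter $Y$. Closed points of $\cY$ are the classical points of $Y$. The ring $A$ is excellent and Jacobson, and we freely use resolution of singularities by blow-ups (cf.\ \cite{Tem12} and \cite{Tem18}) and GAGA for projective $A$-schemes.

\subsection{Singularities}

An {\it snc pair of dimension $e$} is a pair $(\cY,\cD)$ of a regular projective $A$-scheme of pure dimension $e$ and a simple normal crossing divisor on it. We denote by $f \colon \cY \to \cX$ the structure morphism and by $j \colon \cY \setminus \cD \to \cY$ the inclusion. Differential forms on $\cY$ always mean the algebraisations of those on the smooth rigid space $Y$. We put
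\[
M(\cY,\cD) = H^0(\cY,\Omega^e(\log \cD)).
\]
It is a finite $A$-module, and hence a Banach $A$-module.

Suppose that $A$ is a normal domain of dimension $d$ with fraction field $F$. A {\it model} of a finite extension $F'/F$ is an integral regular projective $A$-scheme with function field $F'$. We denote by $\omega_{F'} = \omega_F \otimes_F F'$ the generic fibre of $\Omega^d$ on a model, and by $\omega_A \subset \omega_F$ the module of forms which are regular in codimension one on $\cX$.

The valuation of a prime divisor $E'$ on a model of $F'$ restricts to that of a prime divisor $E$ on a model of $F$, with some ramification index $\rho$, and every $E$ arises in this way. If $\sigma \in \omega_{F'}$ is non-zero and $s = \sigma^{\otimes m}$ lies in $\omega_F^{\otimes m}$, then the ramification formula (cf.\ the proof of \cite{KM98} Proposition 5.20) reads
\begin{equation}
\label{ramification}
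\ord_{E'}(\sigma) + 1 = \rho \left( \frac{\ord_E(s)}{m} + 1 \right).
\end{equation}

We say that $A$ is {\it of log canonical type} if for every maximal ideal $x$ there are $g \in A \setminus x$, $m \geq 1$ and a non-zero $s \in \omega_F^{\otimes m}$ such that:
\begin{itemize}
\item[(a)] $\ord_E(s) \leq 0$ for every prime divisor $E$ of $\Spec A[1/g]$;
\item[(b)] $\ord_E(s) \geq -m$ for every prime divisor $E$ on a model of $F$ with $\ord_E(g) = 0$.
\end{itemize}
In the usual language, $\Delta = -\frac{1}{m} \mathrm{div}(s)$ is effective on $\Spec A[1/g]$ and defines a log canonical pair there.

We say that $A$ is {\it valuatively log canonical} if, for every $m \geq 1$, every non-zero $s \in \omega_F^{\otimes m}$ which is regular in codimension one on $\cX$ satisfies $\ord_E(s) \geq -m$ for all prime divisors $E$ on all models of $F$.

Finally, $A$ is {\it $\Q$-Gorenstein} if a positive reflexive power of $\omega_A$ is invertible. In that case both conditions are equivalent to the usual one that $A$ is {\it log canonical}, as one sees by taking a local generator of that power. For a general normal $A$, these notions are defined on each connected component.

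\subsection{Cohomology with constructible coefficients}

Let $\cY$ be a projective $A$-scheme. We denote by $D^b_c(\cY)$ the category of constructible complexes of $\Z_p$-sheaves. It is the limit over $n$ of the derived $\infty$-categories of constructible $\Z/p^n$-complexes of finite Tor-dimension. The symbols $\cH^k$ and $\tau$ refer to its standard t-structure. For $\cK \in D^b_c(\cY)$ and a quasi-compact quasi-separated adic space $T$ over $Y$, we put
\begin{align*}
\hG_+(T,\cK) &= R\varprojlim_n R\Gamma \bigl( T_{\et}, (\cK/p^n)|_T \otimes^{\bL}_{\Z/p^n} \cO_T^+/p^n \bigr), \\
\hG(T,\cK) &= \hG_+(T,\cK)[1/p].
\end{align*}
Their cohomology groups are denoted by $\hH^i_+(T,\cK)$ and $\hH^i(T,\cK)$. Both functors are exact in $\cK$, and $\hG_+(T,\cK)$ is a derived $p$-complete complex of $\cO^+(T)$-modules. If $T = \Spa(S,S^+)$ is affinoid perfectoid, then $\hG(T,\Z_p) = S$ by \cite{Sch12} Proposition 7.13.

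\begin{prp}
\label{coefficients}
\begin{itemize}
\item[(i)] For a morphism $h \colon \cY \to \cY'$ of projective $A$-schemes and $\cK \in D^b_c(\cY)$, the natural morphism $\hG(Y',Rh_*\cK) \to \hG(Y,\cK)$ is an isomorphism.
\item[(ii)] For an snc pair $(\cY,\cD)$, a lisse sheaf $\bL$ on $\cY \setminus \cD$ extends to the Kummer \'etale site of $(Y,D)$, and $\hG(Y,Rj_*\bL) = R\Gamma(Y_{\pket},\bL \otimes \wh{\cO})$.
\item[(iii)] Let $\cF$ be a Zariski-constructible $\mathbb{F}_p$-sheaf on an affinoid space $T$ over $C$, supported on a Zariski closed subset of dimension $\leq c$. Then $H^i(T_{\et},\cF \otimes \cO^+/p)$ is almost zero for $i > c$.
\end{itemize}
The assertions (i) and (ii) also hold after base change to $C$.
\end{prp}

\begin{proof}
Direct images commute with analytification by \cite{Hub96} Theorems 3.7.2 and 3.8.1.

For (i), the morphism $Rh_*(\cK/p^n) \otimes \cO^+/p^n \to Rh_*(\cK/p^n \otimes \cO^+/p^n)$ is an almost isomorphism over $C$, by the relative primitive comparison theorem (cf.\ \cite{Zav21} Lemma 7.3.7) and induction on $n$. Its geometric stalks are the same over $K$ and over $C$. In both cases, its cone is therefore bounded below uniformly in $n$ and has cohomology sheaves killed by $p$. Such a cone contributes nothing to $\hG$.

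For (ii), the extension exists, and its derived direct image on $Y_{\et}$ is $Rj_*\bL$ modulo each $p^n$, by the purity theorem (cf.\ \cite{DLLZa} Theorem 4.6.1). The Kummer \'etale sheaf $\cO^+/p^n$ is the pullback of the \'etale one, since both have the geometric stalks $k(\bar{y})^+/p^n$. It is flat over $\Z/p^n$. The projection formula and passage to the limit give (ii).

The assertion (iii) is the bound on the almost cohomological dimension in \cite{Zav21} Theorem 7.1.9, applied to an affine formal model of the support.
\end{proof}

\subsection{Logarithmic Sen theory}

Put $K_n = K(\mu_{p^n})$, $K_{\infty} = \bigcup_n K_n$ and $\Gamma = \Gal(K_{\infty}/K)$. Sen operators are normalised to be $1$ on $C(1)$. We use the following known results.

\begin{prp}
\label{Simpson}
Let $(\cY,\cD)$ be an snc pair of dimension $e$.
\begin{itemize}
\item[(i)] For a lisse sheaf $\bL$ on $\cY \setminus \cD$, the sheaf $\bL \otimes \wh{\cO}$ on $Y_{\pket}$ has a resolution $\cA^0 \to \cdots \to \cA^e$ with
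\[
\cA^a = \bL \otimes \cO\mathbb{C}_{\log} \otimes \Omega^a(\log D)(-a).
\]
There is a $\Gamma$-equivariant vector bundle $\cE_{\bL}$ on $Y_{\wh{K}_{\infty}}$ such that the derived direct image of $\cA^a$ on $Y_{\wh{K}_{\infty}}$ is $\cE_{\bL} \otimes \Omega^a(\log D)(-a)$, compatibly with base change to $C$. At a classical point $y \notin D$, its fibre over $C$ is $\bL_{\bar{y}} \otimes C$ with its Galois action. For $\bL = \Z_p$, we have $\cE_{\bL} = \cO$ and the induced differentials vanish. If $Y$ is proper over $K$, the hypercohomology of the resulting complex on $Y_C$ is $H^*((\cY \setminus \cD)_{\bar{K}},\bL) \otimes C$.
\item[(ii)] Every $\Gamma$-equivariant vector bundle $\cE$ on $Y_{\wh{K}_{\infty}}$ descends to $Y_{K_n}$ for large $n$. The derivative of the action on the descended bundle is an $\cO$-linear endomorphism $\Theta$, which induces the Sen operator on each classical fibre. If $\Theta$ is invertible, then $H^i_{\mathrm{cont}}(\Gamma,\cE(V_{\wh{K}_{\infty}})) = 0$ for all $i$ and all affinoid open subsets $V \subset Y$.
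\end{itemize}
\end{prp}

For (i), see \cite{DLLZb} Corollary 2.4.2 and Theorem 3.2.4, and the summary in \cite{Pet23} Theorem 2.1. For (ii), see \cite{Shi18} \S 2 and \cite{Pet23} Proposition 3.2. The last assertion is Tate's usual argument: for large $n$ and a generator $\gamma$ of $\Gal(K_{\infty}/K_n)$, the operator $\gamma - 1$ is invertible both on the sections over $K_n$ and on the kernel of the normalised trace.

Let $(\cY,\cD)$ have dimension $d$. By Proposition \ref{Simpson} (i), the $d$-th direct image of $\wh{\cO}(d)$ on $Y_C$ is $\Omega^d(\log D)$. We obtain an $A_C$-linear edge map
\[
\varepsilon \colon \hH^d(X_C,Rf_*Rj_*\Z_p(d)) = H^d(Y_{C,\pket},\wh{\cO}(d)) \to M(\cY,\cD) \ctimes_K C.
\]

\begin{lmm}
\label{edge}
The map $\varepsilon$ is bounded on the image of $\hH^d_+(X_C,Rf_*Rj_*\Z_p(d))$. Every $\sigma \in M(\cY,\cD)$ is the value of $\varepsilon$ on the pullback of a class in $\hH^d(X,Rf_*Rj_*\Z_p(d))$.
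\end{lmm}

\begin{proof}
Cover $Y_C$ by finitely many affinoids $V = \Spa(B,B^{\circ})$ with toric charts. The target of $\varepsilon$ is a closed subspace of the product of the modules $H^0(V,\Omega^d(\log D))$, so we may test boundedness on each $V$. Let $\Spa(B_{\infty},B_{\infty}^+)$ be the standard perfectoid $\wh{\Z}(1)^d$-cover of $V$. The $d$-th integral cohomology of $V$ is almost isomorphic to the module of coinvariants of $B_{\infty}^+$. Up to a trivialisation of $\Omega^d(\log D)$, the edge map is induced by the continuous projection $B_{\infty} \to B$ to the trivial character (cf.\ \cite{Sch13} Lemmas 5.5 and 5.6, and \cite{DLLZa} \S 6.1). The image of $B_{\infty}^+$ is bounded.

A form $\sigma$ defines, over $K$, a global section $1 \otimes \sigma$ of the last term $\cA^d(d)$ of the resolution of $\wh{\cO}(d)$. Its cohomology class is the required one.
\end{proof}

\section{Logarithmic forms versus perfectoid covers}
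\label{Forms}

Choose a surjection $K\langle T_1,\ldots,T_N \rangle \to A$, and let $u_i \in A^{\times}$ be the image of $1 + pT_i$. Put
\[
A_n = A_C[U_1,\ldots,U_N]/(U_1^{p^n} - u_1,\ldots,U_N^{p^n} - u_N), \qquad X_n = \Spa(A_n,A_n^{\circ}).
\]
The $X_n$ form a tower of finite \'etale covers of $X_0 = X_C$. We denote by $R$ the separated completion of $\varinjlim A_n$ for the spectral seminorm.

The algebra $R$ is perfectoid. Indeed, the functions $1 + pT_i$ identify the unit polydisc with a rational subset of the torus, whose preimage in the perfectoid torus is affinoid perfectoid. The preimage of $X_C$ is Zariski closed in it. By \cite{Sch15} Lemma II.2.2, it is affinoid perfectoid, and $\varinjlim A_n$ has dense image in its algebra. Since it surjects onto every $X_n$, this algebra is $R$.

\begin{thm}
\label{extension}
For every snc pair $(\cY,\cD)$ and every $\sigma \in M(\cY,\cD)$, there is a continuous $A_C$-linear map $\Phi \colon R \to M(\cY,\cD) \ctimes_K C$ with $\Phi(1) = \sigma$.
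\end{thm}

We emphasise that $\cY \setminus \cD$ is not assumed to be affine. Enlarging $\cD$ to make it affine would allow new poles in the values of $\Phi$, and would ruin the application in \S \ref{Sufficiency}. The proof occupies the rest of this section.

\subsection{Weights}
\label{Weights}

Let $L/K$ be finite, and $V$ a finite $\Z_p$-module or a finite-dimensional $\Q_p$-vector space with a continuous action of $G_L$. We say that $V$ {\it has weights in $[0,b]$} if all eigenvalues of the Sen operator of $V \otimes C$ lie in $\{0,-1,\ldots,-b\}$. For $b < 0$, this means $V[1/p] = 0$. The condition passes to subquotients and extensions, and is insensitive to enlarging $L$. A constructible sheaf has weights in $[0,b]$ if its stalks at all closed points do. In the lemmata of this subsection, we may discard torsion.

\begin{lmm}
\label{weight bounds}
Let $(\cY,\cD)$ be an snc pair of dimension $e$, and $\bL$ a lisse sheaf on $\cY \setminus \cD$ with weights in $[0,b]$.
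\begin{itemize}
\item[(i)] We have $\hH^n(Y,Rj_*\bL(m)) = 0$ whenever $m > b + n$.
\item[(ii)] If $A = K$, then every $H^n((\cY \setminus \cD)_{\bar{K}},\bL)$ has weights in $[0,b+e]$.
\item[(iii)] If a closed point $y$ lies on exactly $r$ components of $\cD$, then every $(R^aj_*\bL)_{\bar{y}}$ has weights in $[0,b+r]$.
\end{itemize}
\end{lmm}

\begin{proof}
Consider the operator $\Theta$ of $\cE_{\bL}$. The coefficients of its characteristic polynomial are analytic functions which take finitely many values on the classical points outside $D$. They are therefore locally constant. Hence $\Theta$ is killed, on the whole of $Y$, by a power of $\prod_{i=0}^{b} (\Theta + i)$.

Suppose $m > b + n$ and $a \leq n$. The Sen operator of $\cE_{\bL} \otimes \Omega^a(\log D)(m-a)$ is $\Theta + m - a$, which is invertible. By Proposition \ref{Simpson} and the Cartan--Leray spectral sequence for $K_{\infty}/K$, the sheaf $\cA^a(m)$ has no cohomology on any affinoid open subset of $Y$, and hence none on $Y$. The terms with $a > n$ contribute only to degrees $> n$. This proves (i).

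In (ii), the tensor product of the cohomology with $C$ is filtered by subquotients of the spaces $H^q(Y_C,\cE_{\bL} \otimes \Omega^a(\log D)(-a))$ with $0 \leq a \leq e$. Each of them is the base change of the cohomology of the descended bundle, so its Sen operator is induced by $\Theta - a$. This proves (ii).

We prove (iii). Let $L$ be the residue field of $y$, and $t_1,\ldots,t_e$ a regular system of parameters with $\cD = \{t_1 \cdots t_r = 0\}$ near $y$. By Abhyankar's lemma, the complement of $\cD$ in the henselisation at $y$ has fundamental group $\wh{\Z}(1)^r \rtimes G_L$, where the splitting is given by roots of the $t_i$. Let $V$ be the representation corresponding to $\bL$. Then $(R^aj_*\bL)_{\bar{y}} = H^a(\wh{\Z}(1)^r,V)$. After inverting $p$, this is a $G_L$-subquotient of $V \otimes \bigwedge^a(\Q_p(-1)^r)$, by comparison with Lie algebra cohomology. It suffices to show that $V|_{G_L}$ has weights in $[0,b]$.

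A small neighbourhood of $y$ in $Y$ is a polydisc over $L$ with coordinates $t_i$. For large $k$, let $y_k$ be its $L$-point with $t_i = p^{k!}$ for all $i$. Fix $n$. On a smaller polydisc with $D$ removed, $\bL/p^n$ is the sheaf attached to $V/p^n$ through a finite extension of $L$ and $\nu$-th roots of $t_1,\ldots,t_r$, for some $\nu$. For $k \geq \nu$, the coordinates of $y_k$ are $\nu$-th powers in $L$. Hence $\bL_{\bar{y}_k}/p^n \cong V/p^n$ as $G_L$-modules for all large $k$.

In suitable bases, the $\bL_{\bar{y}_k}$ and $V$ thus form one continuous representation of $G_L$ over the Banach algebra of continuous functions $\N \cup \{\infty\} \to \Q_p$. By Sen theory in families (cf.\ \cite{BC08} \S 4.1), the characteristic polynomials of the Sen operators of $\bL_{\bar{y}_k}$ converge to that of $V$. Their roots lie in $\{0,\ldots,-b\}$, and so do the roots of the limit.
\end{proof}

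\begin{lmm}
\label{compact support}
Let $\cT$ be a separated scheme of finite type and of dimension $\leq c$ over a finite extension $L/K$. If a constructible sheaf $\cF$ on $\cT$ has weights in $[0,b]$, then every $H^n_c(\cT_{\bar{L}},\cF)$ has weights in $[0,b+c]$.
\end{lmm}

\begin{proof}
By stratifying $\cT$, we may assume that it is smooth and affine of pure dimension $c$, and that $\cF$ is lisse and torsion free. The sheaf $\cF' = \cF^{\vee}(-b)$ has weights in $[0,b]$. Lemma \ref{weight bounds} (ii), applied over $L$ to an snc compactification, shows that $H^{2c-n}(\cT_{\bar{L}},\cF')$ has weights in $[0,b+c]$. After inverting $p$, Poincar\'e duality gives
\[
H^n_c(\cT_{\bar{L}},\cF) \cong H^{2c-n}(\cT_{\bar{L}},\cF')^{\vee}(-b-c),
\]
and the assertion follows.
\end{proof}

We say that $\cK \in D^b_c(\cX)$ {\it has level $\leq d$} if every irreducible closed subset $\cZ \subset \cX$ has a dense open subset at whose closed points the stalks of all $\cH^k(\cK)$ have weights in $[0,d - \dim \cZ]$. Such complexes form a triangulated subcategory.

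\begin{lmm}
\label{level}
In the situation of Lemma \ref{weight bounds}, the complex $Rf_*Rj_*\bL$ has level $\leq b + e$.
\end{lmm}

\begin{proof}
Let $\cY_r$ be the locus of points on exactly $r$ components of $\cD$. It has dimension $\leq e - r$. Let $\cZ \subset \cX$ be irreducible and closed of dimension $c$. For $x$ in a dense open subset of $\cZ$, the fibre of every $\cY_r$ over $x$ has dimension $\leq e - r - c$.

Let $x$ be such a closed point. By proper base change, the stalk of $Rf_*Rj_*\bL$ at $x$ is an iterated extension of shifts of the complexes $R\Gamma_c(\cY_{r,\bar{x}},R^aj_*\bL)$. By Lemma \ref{weight bounds} (iii) and Lemma \ref{compact support}, their cohomology has weights in $[0,(b+r) + (e-r-c)] = [0,b+e-c]$.
\end{proof}

\subsection{Truncation}
\label{Truncation}

We call $\cP \in D^b_c(\cX)$ {\it $d$-small} if each $\cH^k(\cP)$ is supported on a closed subset of dimension $\leq d - k$. The construction below is the gluing construction of the perverse truncation in \cite{BBD82} \S 1.4. We carry it out in order to follow the weights.

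\begin{lmm}
\label{truncation}
If $\cK \in D^b_c(\cX)$ has level $\leq d$, then there is a morphism $\cP \to \cK$ from a $d$-small complex such that $\hH^d(X,\cP(d)) \to \hH^d(X,\cK(d))$ is surjective.
\end{lmm}

\begin{proof}
Suppose that $\cK$ satisfies the support condition outside a reduced closed subscheme $\cZ$ of dimension $\leq e$. We can start with $\cZ = \cX$, and we argue by induction on $e$. If $\cZ$ is empty, we take $\cP = \cK$.

Choose a regular open subscheme $\cS \subset \cZ$, empty or of pure dimension $e$, such that $\dim(\cZ \setminus \cS) < e$ and each $\bL_k = \cH^k(\cK)|_{\cS}$ is lisse with weights in $[0,d-e]$. Let $i \colon \cS \to \cX$ be the immersion, and define $\cK'$ by the distinguished triangle
\[
\cK' \to \cK \to \cQ = Ri_* \tau^{> d-e} i^* \cK.
\]
The complex $\cK'$ agrees with $\cK$ outside $\cZ$, and with $\tau^{\leq d-e} i^*\cK$ on $\cS$. Thus it satisfies the support condition outside $\cZ \setminus \cS$.

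The complex $\cQ$ is an iterated extension of the complexes $Ri_*\bL_k[-k]$ with $k > d - e$. Resolving the closure of $\cS$, we get an snc pair $(\cY,\cD)$ of dimension $e$ with $\cY \setminus \cD = \cS$, so that $Ri_* = Rf_*Rj_*$. By Lemma \ref{level}, $\cQ$ has level $\leq (d - e) + e = d$. Hence so does $\cK'$. Moreover, $k > d - e$ is equivalent to $d > (d-e) + (d-k)$. Proposition \ref{coefficients} (i) and Lemma \ref{weight bounds} (i) therefore give
\[
\hH^d(X,Ri_*\bL_k(d)[-k]) = \hH^{d-k}(Y,Rj_*\bL_k(d)) = 0.
\]
It follows that $\hH^d(X,\cQ(d)) = 0$, and that $\hH^d(X,\cK'(d)) \to \hH^d(X,\cK(d))$ is surjective. We conclude by applying the induction hypothesis to $\cK'$.
\end{proof}

\subsection{Bounded traces}
\label{Traces}

Let $\pi \colon X_{n+1} \to X_n$ be the projection. The trace $\pi_*\Z_p \to \Z_p$ is a surjection of lisse sheaves. For $\cP \in D^b_c(\cX)$, it induces an $A_n^{\circ}$-linear map
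\[
\tr \colon \hH^d_+(X_{n+1},\cP) \to \hH^d_+(X_n,\cP).
\]

\begin{lmm}
\label{almost surjective}
If $\cP$ is $d$-small, then the cokernel of $\tr$ is almost zero.
\end{lmm}

\begin{proof}
Let $\mathbb{B}$ be the kernel of $\pi_*\Z_p \to \Z_p$, which is lisse and torsion free. The cokernel embeds into $W = \hH^{d+1}_+(X_n,\cP \otimes \mathbb{B})$.

The $k$-th cohomology sheaf of $(\cP \otimes \mathbb{B})/p$ is supported over the union of the supports of $\cH^k(\cP)$ and $\cH^{k+1}(\cP)$, and hence in dimension $\leq d - k$. By Proposition \ref{coefficients} (iii), the reduction modulo $p$ of $\hG_+(X_n,\cP \otimes \mathbb{B})$ has almost zero cohomology in degrees $> d$. Thus $W/pW$ is almost zero.

Let $c \in \mathfrak{m}_C$ satisfy $|c| > |p|$. Then $cW \subset pW = (p/c) \cdot cW$. The module $W$ is derived $p$-complete, and so is $cW$, being the image of an endomorphism of $W$. The derived Nakayama lemma gives $cW = 0$.
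\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Let $d$ be the dimension of $\cY$, and put $\cK = Rf_*Rj_*\Z_p$. It has level $\leq d$ by Lemma \ref{level}. Take $\cP \to \cK$ as in Lemma \ref{truncation}, and denote again by $\varepsilon$ the induced map
\[
\hH^d(X_0,\cP(d)) \to M(\cY,\cD) \ctimes_K C.
\]
By Lemma \ref{edge} and Lemma \ref{truncation}, $\sigma$ lies in its image. After multiplying $\sigma$ by a power of $p$, we have $\sigma = \varepsilon(\eta_0)$ for some $\eta_0 \in \hH^d_+(X_0,\cP(d))$.

Choose $c_1,c_2,\ldots \in \mathfrak{m}_C$ with $|c_1 \cdots c_n| \geq |p|$ for all $n$. By Lemma \ref{almost surjective}, we can inductively choose $\eta_n \in \hH^d_+(X_n,\cP(d))$ with $\tr(\eta_n) = c_n \eta_{n-1}$. Let $\tr_n$ be the composite of the traces from $X_n$ to $X_0$, and define an $A_C$-linear map by
\[
\Phi_n \colon A_n \to M(\cY,\cD) \ctimes_K C, \qquad r \mapsto (c_1 \cdots c_n)^{-1} \, \varepsilon(\tr_n(r \eta_n)).
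\]
Since the trace from $X_{n+1}$ to $X_n$ is $A_n$-linear, $\Phi_{n+1}$ extends $\Phi_n$. We also have $\Phi_0(1) = \sigma$.

If $r \in A_n$ has spectral seminorm $\leq 1$, then $r \in A_n^{\circ}$, and hence
\[
\Phi_n(r) \in p^{-1} \varepsilon \bigl( \hH^d_+(X_0,\cP(d)) \bigr).
\]
This set is independent of $n$, and is bounded by Lemma \ref{edge}. Therefore $\varinjlim \Phi_n$ is continuous for the spectral seminorm, and extends to $R$.
\end{proof}

\section{Sousperfectoid algebras versus log canonical singularities}
\label{Classification}

We keep the perfectoid algebra $R$ of \S \ref{Forms}.

\begin{thm}
\label{main}
Let $A$ be a normal affinoid $K$-algebra.
\begin{itemize}
\item[(i)] If $A$ is of log canonical type, then $A_C \to R$ has a continuous $A_C$-linear retraction, and $A \to R$ has a continuous $A$-linear retraction.
\item[(ii)] If there is a perfectoid Banach $A$-algebra $S$ such that $A/I \to S/IS$ is injective for every ideal $I \subset A$, then $A$ is valuatively log canonical.
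\end{itemize}
In particular, if $A$ is $\Q$-Gorenstein, then $A$ is sousperfectoid if and only if it is log canonical.
\end{thm}

The last assertion follows from (i) and (ii), because a retraction of $A \to S$ implies the hypothesis of (ii). All conditions can be checked on connected components. In the proofs, we therefore assume that $A$ is a domain of dimension $d$ with fraction field $F$.

\subsection{Construction of a retraction}
\label{Sufficiency}

\begin{proof}[Proof of Theorem \ref{main} (i)]
The values $\varphi(1)$ of the continuous $A_C$-linear maps $\varphi \colon R \to A_C$ form an ideal $J \subset A_C$. We show that $J \cap A$ is contained in no maximal ideal $x$ of $A$.

Take $g$, $m$ and $s$ satisfying (a) and (b) at $x$. Choose a finite extension $F'/F$ and $\sigma \in \omega_{F'}$ with $\sigma^{\otimes m} = s$. Let $\cY$ be a model of $F'$ on which the divisor of $\sigma$ has snc support. Let $\cD$ be the sum of the prime divisors $E'$ on $\cY$ with $\ord_{E'}(\sigma) < 0$ and $\ord_{E'}(g) = 0$. By (b) and (\ref{ramification}), the poles of $\sigma$ along $\cD$ are simple. Hence $g^k \sigma \in M = M(\cY,\cD)$ for some $k$. By Theorem \ref{extension}, there is a continuous $A_C$-linear map $\Phi \colon R \to M \ctimes_K C$ with $\Phi(1) = g^k \sigma$.

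Consider the $A$-linear map
\[
\lambda \colon M \to F, \qquad \mu \mapsto \Tr_{F'/F}(\mu/\sigma).
\]
We claim that its image lies in $A[1/g]$. Let $E$ be a prime divisor of $\Spec A[1/g]$. Every extension of its valuation to $F'$ is given by a prime divisor $E'$ on $\cY$, with some ramification index $\rho$. Let $\mu \in M$. If $E' \subset \cD$, then $\ord_{E'}(\mu/\sigma) \geq 0$. Otherwise $\ord_{E'}(\mu) \geq 0$, while $\ord_{E'}(\sigma) \leq \rho - 1$ by (a) and (\ref{ramification}). In both cases,
\[
\ord_{E'}(\mu/\sigma) \geq 1 - \rho.
\]
The residue field of $E$ has characteristic $0$, so this says that $\mu/\sigma$ lies in the inverse different at $E$. Thus $\lambda(\mu)$ is regular at $E$, and the claim follows from normality.

Since $M$ is finite, $g^l \lambda(M) \subset A$ for some $l$. The map $g^l \lambda \colon M \to A$ is continuous, as is every linear map between finite $A$-modules. Composing its base change to $C$ with $\Phi$, we get $[F':F] \, g^{k+l} \in J$. This element of $A$ is not in $x$.

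Therefore $1 \in J$, which is the first assertion. As $K$ is spherically complete, $K \to C$ has a continuous $K$-linear retraction. It induces a continuous $A$-linear retraction of $A \to A_C$, and the second assertion follows.
\end{proof}

\subsection{Necessity of logarithmic poles}

The converse requires two lemmata. The first is a form of the factorisation through the Du Bois complex which underlies \cite{BMP24b} Theorem C.

\begin{lmm}
\label{factorisation}
Let $\cZ \subsetneq \cX$ be a closed subset with radical ideal $I$. Let $(\cY,\cD)$ be an snc pair such that $f$ is birational, is an isomorphism over $\cX \setminus \cZ$, and satisfies $\cD = f^{-1}(\cZ)_{\mathrm{red}}$. For every perfectoid Banach $A$-algebra $S$, there is a morphism
\[
t \colon R\Gamma(\cY,\cO(-\cD)) \to S
\]
in the derived category of abstract $A$-modules which induces the structure map on $H^0(\cY,\cO(-\cD)) = I$.
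\end{lmm}

\begin{proof}
The maps $\cO^+ \to \cO^+/p^n$ induce morphisms $R\Gamma(T,\cO) \to \hG(T,\Z_p)$ for $T = X$, $Z$, $Y$, $D$, compatible with pullback. Let $j' \colon \cX \setminus \cZ \to \cX$ be the inclusion. Taking the fibres of the restrictions from $X$ to $Z$ and from $Y$ to $D$, we obtain a commutative square
\[
\begin{array}{ccc}
I & \longrightarrow & \hG(X,j'_!\Z_p) \\
\downarrow & & \downarrow \\
R\Gamma(\cY,\cO(-\cD)) & \longrightarrow & \hG(Y,j_!\Z_p).
\end{array}
\]
Since $Rf_*j_!\Z_p = j'_!\Z_p$, the right arrow is an isomorphism by Proposition \ref{coefficients} (i). We define $t$ as the composite of the bottom arrow, the inverse of the right arrow, and
\[
\hG(X,j'_!\Z_p) \to \hG(X,\Z_p) \to \hG(\Spa(S,S^{\circ}),\Z_p) = S. \qedhere
\]
\end{proof}

\begin{lmm}
\label{perfectoid trace}
Let $A'$ be the normalisation of $A$ in a finite Galois extension $F'/F$, and $S$ a perfectoid Banach $A$-algebra. There are a perfectoid Banach $A'$-algebra $S'$ and an $A$-linear map $\Tr \colon S' \to S$ compatible with $\Tr_{F'/F} \colon A' \to A$.
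\end{lmm}

\begin{proof}
An integral algebra over a perfectoid ring has an initial map to a perfectoid ring (cf.\ \cite{BS22} Theorem 10.11). Apply this to $S^{\circ} \otimes_{A^{\circ}} A'^{\circ}$ and invert $p$. We obtain a perfectoid Banach algebra $S'$ which is initial among those receiving compatible maps from $S$ and $A'$. Let $S'^+$ be the smallest ring of integral elements containing the image of $S^{\circ}$. Put $T = \Spa(S,S^{\circ})$ and $T' = \Spa(S',S'^+)$.

The group $G = \Gal(F'/F)$ acts on $S'$ by universality. Since $A = A'^G$, it acts transitively on the non-empty set of extensions to $A'$ of any homomorphism from $A$ to an algebraically closed field. Hence $T' \to T$ and $G \times T' \to T' \times_T T'$ are surjective maps of affinoid perfectoid spaces. The structure sheaf is a v-sheaf (cf.\ \cite{Sch17} Theorem 8.7), so $S'^G = S$. We put $\Tr = \sum_{\gamma \in G} \gamma$.
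\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Let $s \in \omega_F^{\otimes m}$ be non-zero and regular in codimension one, and $E$ a prime divisor on a model of $F$. Choose a finite Galois extension $F'/F$ and $\sigma \in \omega_{F'}$ with $\sigma^{\otimes m} = s$. Take $A'$ and $S'$ as in Lemma \ref{perfectoid trace}. Choose $I \subset A'$ and an snc pair $(\cY,\cD)$ as in Lemma \ref{factorisation} for $A'$, such that a divisor $E'$ above $E$ appears on $\cY$. Put $M = M(\cY,\cD)$. By (\ref{ramification}), it suffices to prove $\sigma \in M$. We check this at a maximal ideal $x$ of $A$. Let $\wh{A}$ be the completed local ring.

Since $A$ is excellent and reduced, the hypothesis implies that $A \to S$ is universally injective, by M.\ Hochster's theorem on cyclic purity (cf.\ \cite{Hoc77}). Tensoring with the injective hull of $A/x$ and taking Matlis duals, we obtain an $A$-linear map $\varphi \colon S \to \wh{A}$ with $\varphi(1) = 1$.

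Put $\omega_A^{\vee} = \Hom_A(\omega_A,A)$. For $\theta \in \omega_A^{\vee}$, the element $\theta(\sigma) \in F'$ satisfies $\theta(\sigma)^m = \theta^{\otimes m}(s)$. The latter is regular in codimension one and so lies in $A$. Hence $\theta(\sigma) \in A'$. As $\omega_A$ is reflexive and $\wh{A}$ is flat, we can define an $A$-linear map
\[
\psi \colon S' \to \Hom_A(\omega_A^{\vee},\wh{A}) = \omega_A \otimes_A \wh{A}, \qquad \psi(r)(\theta) = \varphi \bigl( \Tr(r \, \theta(\sigma)) \bigr).
\]
For $a \in A'$, we have $\psi(a) = \Tr_{F'/F}(a\sigma) \otimes 1$.

Let $\omega_A^{\bullet}$ be the dualising complex, shifted so that its lowest cohomology is $\omega_A$ in degree $0$. Grothendieck duality and flat base change give
\[
\Hom_{D(A)} \bigl( R\Gamma(\cY,\cO(-\cD)), \, \omega_A^{\bullet} \otimes_A \wh{A} \bigr) = M \otimes_A \wh{A},
\]
where $D(A)$ is the derived category of abstract $A$-modules. The morphism corresponding to $\mu$ induces $a \mapsto \Tr_{F'/F}(a\mu)$ on $H^0 = I$.

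Let $t$ be the morphism of Lemma \ref{factorisation} for $S'$, and let $\mu$ correspond to the composite of $\psi \circ t$ with $\omega_A \otimes_A \wh{A} \to \omega_A^{\bullet} \otimes_A \wh{A}$. Then
\[
\Tr_{F'/F}(a\mu) = \Tr_{F'/F}(a\sigma) \otimes 1 \qquad (a \in I).
\]
The non-zero ideal $I$ spans $F'$ over $F$, and the trace pairing is perfect. Hence $\sigma \otimes 1 = \mu$ in $\omega_{F'} \otimes_A \wh{A}$. By the faithful flatness of $A_x \to \wh{A}$, we conclude that $\sigma \in M_x$.
\end{proof}

\subsection{Consequences and examples}

\begin{crl}
Every smooth affinoid $K$-algebra is sousperfectoid. A normal $\Q$-Gorenstein affinoid $K$-algebra is sousperfectoid as soon as every classical point has a sousperfectoid affinoid neighbourhood.
\end{crl}

\begin{proof}
Regular rings are log canonical, and log canonicity can be tested on the completed local rings at maximal ideals. Now apply Theorem \ref{main}.
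\end{proof}

\begin{crl}
Let $A$ be normal and of log canonical type, and $B$ any sousperfectoid Banach $C$-algebra. Then $A \ctimes_K B$ is sousperfectoid. In particular, it is stably uniform and satisfies Tate's acyclicity for every rational cover.
\end{crl}

\begin{proof}
Let $B \to B'$ be a split homomorphism to a perfectoid algebra. By Theorem \ref{main} (i), the homomorphism $A \ctimes_K B = A_C \ctimes_C B \to R \ctimes_C B'$ is split. Its target is perfectoid by \cite{Sch12} Proposition 6.18. The last assertion follows from \cite{SW20} Proposition 6.3.4 and \cite{BV18} Theorem 7.
\end{proof}

\begin{exm}
Let $n \geq 2$, and let $h \in K[T_0,\ldots,T_n]$ be homogeneous of degree $a$ and define a smooth projective hypersurface. The algebra $A = K\langle T_0,\ldots,T_n \rangle/(h)$ is normal and Gorenstein. Blowing up the origin gives a log resolution, on which a generator of $\omega_A$ has order $n - a$ along the exceptional divisor. Hence $A$ is sousperfectoid if and only if $a \leq n + 1$.

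For instance, the cone over a smooth plane cubic is sousperfectoid whether the reduction of the cubic is ordinary, supersingular or bad. The cone over a smooth plane quartic is never sousperfectoid, although it is normal and stably uniform.
\end{exm}

\section{Application to descent for Banach modules}
\label{Descent}

We denote by $\Mod(A)$ the quasi-Abelian category of non-Archimedean Banach $A$-modules, and by $\Der^-(A)$ its bounded above derived category. A homomorphism $\iota \colon A \to S$ of Banach algebras gives the functors $\iota^* = S \ctimes_A (\cdot)$ and $\bL\iota^* = S \ctimes^{\bL}_A (\cdot)$, which are left adjoint to the restriction of scalars $\iota_*$.

As in the last section of \cite{BM21}, we say that $\iota$ satisfies {\it non-derived} (resp.\ {\it derived}) {\it effective descent} if the comparison functor from $\Mod(A)$ (resp.\ $\Der^-(A)$) to the descent category of the monad $\iota_*\iota^*$ (resp.\ $\iota_*\bL\iota^*$) is an equivalence. The derived notion is the one for triangulated categories in \cite{Bal12}.

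\begin{thm}
\label{descent}
For a normal $\Q$-Gorenstein affinoid $K$-algebra $A$, the following are equivalent, where $\iota$ ranges over continuous homomorphisms from $A$ to perfectoid algebras:
\begin{itemize}
\item[(i)] The algebra $A$ is log canonical.
\item[(ii)] The algebra $A$ is sousperfectoid.
\item[(iii)] For some $\iota$, the functor $\bL\iota^*$ is faithful.
\item[(iv)] For some $\iota$, the functor $\iota^*$ is faithful.
\item[(v)] Some $\iota$ satisfies derived effective descent.
\item[(vi)] Some $\iota$ satisfies non-derived effective descent.
\end{itemize}
When they hold, one can take for $\iota$ the homomorphism $A \to R$ of \S \ref{Forms}. For an arbitrary normal $A$, each of (ii)--(vi) holds if $A$ is of log canonical type, and implies that $A$ is valuatively log canonical.
\end{thm}

The categorical part of the proof is contained in the following lemma.

\begin{lmm}
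\label{categorical}
For a homomorphism $\iota \colon A \to S$ of Banach algebras, the following are equivalent: $\iota$ splits in $\Mod(A)$; the functor $\bL\iota^*$ is faithful; $\iota$ satisfies derived effective descent. They imply non-derived effective descent, which in turn implies that $\iota^*$ is faithful.
\end{lmm}

\begin{proof}
A retraction of $\iota$ induces natural retractions of the units of both monads. Hence $\bL\iota^*$ is faithful. It also follows that $\iota$ satisfies non-derived effective descent, because a monad with split unit on an idempotent complete category is of effective descent type (cf.\ \cite{Mes06} Corollary 3.17).

Conversely, suppose that $\bL\iota^*$ is faithful, and take a distinguished triangle $W \to A \to S \to W[1]$ in $\Der^-(A)$. The morphism $\bL\iota^*(\iota)$ is split by the multiplication of $S$. Thus $\bL\iota^*$ kills $W \to A$, which is therefore zero. So $\iota$ splits in $\Der^-(A)$, and hence in its full subcategory $\Mod(A)$ (cf.\ \cite{Sch99} Corollary 1.2.28).

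The category $\Der^-(A)$ is idempotent complete (cf.\ \cite{BS01} Lemma 2.4). By \cite{Bal12} Corollary 3.1, derived effective descent is then equivalent to the faithfulness of $\bL\iota^*$. Finally, $\iota^*$ is the composite of the comparison functor and a faithful forgetful functor, which gives the last implication.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
If $A$ is of log canonical type, then Theorem \ref{main} (i) and Lemma \ref{categorical} give (ii)--(vi) for $A \to R$. By Lemma \ref{categorical}, each of (ii)--(vi) implies (iv).

Suppose that $\iota^*$ is faithful for some $\iota \colon A \to S$ with $S$ perfectoid. Every ideal $I \subset A$ is closed, so $A/I \in \Mod(A)$. If $a \in A$ satisfies $\iota(a) \in IS$, then $\iota^*$ kills the morphism $A \to A/I$ sending $1$ to $a$. Hence $a \in I$. By Theorem \ref{main} (ii), $A$ is valuatively log canonical. In the $\Q$-Gorenstein case, both log canonical type and valuative log canonicity are equivalent to (i).
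\end{proof}

\end{document}
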